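\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theor}{Theorem}
\newtheorem{corol}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\newcommand{\wt}{\widetilde}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Networks, cuts and a linear time solution\\ of Whitehead's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Using minimal cuts in the boundary of a free group, we prove that the automorphism problem in a free group of any fixed finite rank is solvable in worst-case linear time. A shortest element of an automorphic orbit can also be found in linear time. Both results extend to tuples of elements and to tuples of conjugacy classes.
\end{abstract}

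\section{Introduction}

Let $F=F(a_1,\dots,a_k)$ be a free group of rank $k\ge2$. The \emph{automorphism problem}, or \emph{Whitehead's problem}, is to recognize when two given elements of $F$ lie in the same orbit of $Aut(F)$. Whitehead~\cite{Wh} solved it in 1936 by an algorithm with two stages. The first stage shortens each input by elementary automorphisms until it is \emph{minimal}, that is, shortest in its orbit. This takes time $O(n^2)$ on inputs of length $n$. The second stage searches through the minimal elements of one orbit, and the obvious bound for it is exponential.

For $k=2$ the whole algorithm is quadratic, by work of Myasnikov and Shpilrain~\cite{MS} and of Khan~\cite{Khan}. In higher rank, Lee~\cite{Lee} bounded the number of minimal cyclic words in an orbit by $O(n^{2k-3})$, assuming that different generators occur different numbers of times. She also showed that this exponent is attained. Thus no method that lists the minimal elements can have an exponent independent of the rank. Roig, Ventura and Weil~\cite{RVW} made the first stage polynomial in $k$, with a bound that is still quadratic in $n$. The recent survey~\cite{Sh} records the worst-case complexity of the second stage as an open problem.

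Much more is known about random inputs. Kapovich, Schupp and Shpilrain~\cite{KSS} proved that Whitehead's algorithm is generically linear. Kapovich~\cite{Ka,Ka2} used geodesic currents to analyze it on automorphic images of random words and on other random inputs. The paper~\cite{Ka}, which is our starting point, contrasts the speed observed in practice with the lack of good worst-case bounds. We show that a different algorithm achieves linear time on all inputs.

\begin{conv}
All algorithms are deterministic. Time is measured on the standard word RAM, where memory access and arithmetic and Boolean operations on $O(\log n)$-bit integers have unit cost. The rank $k$ is fixed, and the implied constants depend on it. The \emph{size} of a tuple of words is its total length plus the number of its entries.
\end{conv}

We prove the following.

\begin{theor}\label{A}
Let $F$ be a free group of finite rank $k\ge2$. Each of the following tasks can be performed in worst-case time $O(n)$.
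\begin{enumerate}
\item Given $u,v\in F$ of length at most $n$, decide whether $\phi(u)=v$ for some $\phi\in Aut(F)$.
\item Given $u\in F$ of length at most $n$, find a minimal element of $Aut(F)u$.
\item Solve the same two problems for tuples of elements, or for tuples of conjugacy classes, of size at most $n$. The number of entries is arbitrary, and minimality refers to total length.
\end{enumerate}
\end{theor}

To our knowledge no subquadratic bound was known for (1) or (2), even when $k=2$. The constants grow rapidly with $k$, and we make no attempt to estimate them.

The proof cuts a word along a free splitting that it crosses as few times as possible, and proceeds by induction on the rank. The pieces form what we call a \emph{network}. Sections~\ref{s:tight} and~\ref{s:min} find such a splitting in $O(\log n)$ rounds of long moves. A round takes time $O(n)$ if words are stored letter by letter, and time $O(n/\log n)$ if they are packed into machine words. Section~\ref{s:split} shows that the splitting can be chosen with bounded ambiguity, up to symmetries of the input. As a result we attach to each word a list of boundedly many elements of its orbit, in such a way that two words are equivalent exactly when their lists meet.

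Several ideas come from earlier work. We regard a word as an invariant family of lines, as in~\cite{Ka}. Minimal cuts in Whitehead graphs were used in~\cite{RVW}, the ordering of generators by frequency in~\cite{Lee}, and blow-ups of marked graphs in~\cite{CV}. The rounds in Section~\ref{s:min} are modelled on lattice reduction~\cite{LLL}. The uncrossing arguments belong to the theory of the cactus of minimal cuts~\cite{DKL,EP}. Cut sets of line patterns in free groups, and the exceptional role of surfaces, were studied by Cashen and Macura~\cite{CM} and by Cashen~\cite{Ca}.

Two familiar problems are special cases.

\begin{corol}\label{B}
The following can be decided in linear time.
\begin{enumerate}
\item Whether an element of $F$ is primitive and, more generally, whether a tuple is part of a free basis.
\item Whether two tuples of closed curves on a fixed compact orientable surface with nonempty boundary and negative Euler characteristic, given as words, are related up to homotopy by a homeomorphism.
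\end{enumerate}
\end{corol}

\section{Networks and cuts}\label{s:net}

From now on we allow $k=1$. Let $\mathcal R$ be the rose with petals $a_1,\dots,a_k$.

\begin{defn}[Networks]
A \emph{network} $N$ over $F$ is a space $Y$ with a homotopy class of maps $Y\to\mathcal R$. Here $Y$ is the disjoint union of a finite graph and finitely many circles, and no circle is null-homotopic in $\mathcal R$. The vertices of the graph are \emph{terminals} and its edges are \emph{strands}. The circles carry no terminals. The \emph{group} of a component of $Y$ is the image of its fundamental group in $F$, defined up to conjugacy.

Let $\wt Y\to Y$ be the pull-back of the universal cover of $\mathcal R$. Lifts of terminals are again called terminals. A \emph{link} is either a lift of a strand or a \emph{line}, that is, a component of the preimage of a circle. The endpoints of a link are terminals in the first case and points of $\partial F$ in the second.

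Let $N'$ be a network over $F'$ and let $\iota:Y\to Y'$ be a homeomorphism matching the terminals. An \emph{equivalence along $\iota$} is an isomorphism $\phi:F\to F'$ together with a $\phi$-equivariant lift $\wt Y\to\wt Y'$ of $\iota$.
\end{defn}

Thus $N$ and $N'$ are equivalent along $\iota$ when their defining maps agree up to homotopy and a homotopy equivalence of roses. A tuple of nontrivial conjugacy classes is a network of circles. A tuple of elements is a network with one terminal. Since conjugations are automorphisms, in both cases equivalence along the obvious $\iota$ is automorphic equivalence.

\begin{defn}[Models]
A \emph{core graph} is a finite graph, possibly empty or disconnected, with all valences at least two. A \emph{model} of $N$ consists of a connected core graph $\Gamma$ with an identification $\pi_1\Gamma=F$, and a \emph{placement}: an equivariant map $p$ from the terminals of $\wt Y$ to the vertices of the tree $\wt\Gamma$.

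Strands are then represented by reduced paths in $\Gamma$, and circles by cyclically reduced loops. The \emph{weight} of an edge is the number of times these traverse it, in either direction. The \emph{length} of the model is the sum of the weights, and its \emph{size} is the length plus the number of strands. We write $\Gamma(s)$ for the union of the edges of weight at least $s$.
\end{defn}

\begin{conv}
We fix an upper bound $d$ for the number of terminals of $Y$. The word ``bounded'' and the $O$-notation refer to constants depending only on $k$ and $d$. All graphs $\Gamma$ will have boundedly many edges. The algorithms store $\Gamma$ and the paths in it, but need not store the identification $\pi_1\Gamma=F$.
\end{conv}

\begin{defn}[Cuts]
Let $\Omega$ be the union of $\partial F$, whose points we call \emph{ends}, and the set of terminals of $\wt Y$. For an oriented edge $e$ of $\wt\Gamma$, the \emph{branch} $B_e\subset\Omega$ consists of the ends and terminals on the side to which $e$ points. We say that it is a branch \emph{at} the origin of $e$.

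A \emph{cut} is a finite Boolean combination of branches and single terminals. Equivalently, it is a clopen set in the natural compact topology of $\Omega$, so this notion does not depend on the model. A cut containing no ends is finite.

For disjoint cuts $P,Q$ let $L(P,Q)$ be the finite set of links joining them, and let $\mu(P,Q)=|L(P,Q)|$. Put $\delta U=L(U,U^c)$. The \emph{capacity} of $U$ is $c(U)=|\delta U|$.

A cut is \emph{essential} if both it and its complement contain ends. Let $\lambda$ be the least capacity of an essential cut. Essential cuts of capacity $\lambda$ are \emph{minimal}. Two cuts $U,V$ \emph{cross} if each of the four \emph{corners} $U\cap V$, $U\cap V^c$, $U^c\cap V$, $U^c\cap V^c$ contains an end.
\end{defn}

Every branch $B_e$ is essential, and $c(B_e)$ is the weight of the image of $e$. Counting links gives, for disjoint $P,Q$ and arbitrary $U,V$,
\begin{align}
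c(P)+c(Q)&=c(P\cup Q)+2\mu(P,Q),\label{e:add}\\
c(U)+c(V)&=c(U\cap V)+c(U\cup V)+2\mu(U\setminus V,V\setminus U).\label{e:sub}
\end{align}
The next lemma is immediate from \eqref{e:sub}.

\begin{lem}\label{l:uncross}
Let $V$ be a minimal cut and $U$ any cut.
\begin{enumerate}
\item If $U\cap V$ contains an end, then $c(U\cup V)\le c(U)$.
\item If $U$ is minimal and both $U\cap V$ and $U^c\cap V^c$ contain ends, then $U\cap V$ and $U\cup V$ are minimal, and no link joins $U\setminus V$ to $V\setminus U$.
\end{enumerate}
In particular, if two minimal cuts cross, then their corners are minimal and no link joins opposite corners.
\end{lem}

We modify models in three ways. First, we may \emph{collapse} an edge that is not a loop. Second, a \emph{local cut} is a union $Z$ of some of the branches and terminals at one vertex of $\wt\Gamma$. If $Z$ is essential we may \emph{blow it up}: split the corresponding vertex of $\Gamma$ in two according to $Z$, and join the two vertices by a new edge. This edge has $Z$ as a branch. Neither operation affects the branches of the other edges. The third operation uses the following construction.

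\begin{defn}[Induced networks]
Let $\Delta\subseteq\Gamma$ be a connected subgraph that is not a tree. The \emph{induced network} $N_\Delta$ is a network over $\pi_1\Delta$. Its terminals are the terminals of $N$ placed in $\Delta$ and the half-edges outside $\Delta$ that are incident to $\Delta$. Its circles are the circles of $N$ lying in $\Delta$. Its strands are the maximal subpaths in $\Delta$, possibly trivial, of the strands and of the other circles.
\end{defn}

Fix a component $\wt\Delta$ of the preimage of $\Delta$. Call $B_e$ \emph{attached} if $e$ starts on $\wt\Delta$ and does not lie in it. The space $\Omega$ of $N_\Delta$ is obtained from that of $N$ by shrinking each attached branch to a terminal. Hence cuts of $N_\Delta$ are the same as cuts of $N$ that divide no attached branch, and the capacities agree. Any cut divides only finitely many attached branches.

We may replace the model of $N_\Delta$ by any other model, and reattach the outside edges at the new positions of their half-edges. This gives a new model of $N$ in which the branches of the outside edges are unchanged.

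\section{Tight models}\label{s:tight}

\begin{defn}[Tight placements]
A placement is \emph{tight} if $c(B_e\cup Z)\ge c(B_e)$ for every oriented edge $e$ of $\wt\Gamma$ and every set $Z$ of terminals placed at its origin. By \eqref{e:add}, this means that $\mu(Z,B_e)\le c(Z)/2$.
\end{defn}

Terminals at one vertex lie in different $F$-orbits. So we can slide $Z$ across $e$ equivariantly, which replaces $B_e$ by $B_e\cup Z$ and does not affect other orbits of edges. Thus a placement that is not tight can be shortened by one slide.

\begin{lem}\label{l:prune}
Suppose that the placement is tight.
\begin{enumerate}
\item If no end of the branch $B$ lies in the cut $U$, then $c(U\setminus B)\le c(U)$.
\item Every branch has the least capacity among cuts with the same ends.
\end{enumerate}
Consequently, for a given $\Gamma$, the tight placements are exactly the shortest ones, and they minimize the weight of each edge separately.
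\end{lem}

\begin{proof}
Let $B=B_e$. The set $U\cap B$ is finite. Choose a vertex $v$ carrying some of its terminals, as far from $e$ as possible, and let $Z$ be the set of these terminals at $v$. Let $f$ be the edge from $v$ towards the origin of $e$. At least half of the links of $\delta Z$ lead to points outside $B_f$, and those points are in $B\setminus U$. Hence $c(U\setminus Z)\le c(U)$, and (1) follows by induction. For (2), let $U$ have the same ends as $B$. Apply (1) to $U$ and $B$, and then to the complement of $U$ and the opposite branch, choosing in each case the side that has no ends in the branch; explicitly, $c(U)\ge c(U\setminus B^c)\ge c\bigl((U\cap B)^c\setminus B\bigr)=c(B)$.
\end{proof}

There are exponentially many vertices to which a terminal might have to move. We now confine it to boundedly many rays.

\begin{defn}[Probes]\label{d:probe}
Fix any placement $p$. For terminals $y',y''$ of $\wt Y$ in the same orbit, put $\omega(y',y'')=p(y')$ if $y'=y''$, and $\omega(y',y'')=h^{+\infty}$ if $y''=hy'$ with $h\ne1$.

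Given a terminal $y$ and an orbit $O$ of terminals, list with multiplicity the neighbours of $y$ in $\wt Y$ that belong to $O$. If one terminal fills more than half of this list, form a second list by deleting it. Discard empty lists. A terminal that fills at least $1/8$ of one of these lists is a \emph{frequent neighbour} of $y$.

Spread each list evenly over $[0,1)$, with equal entries consecutive, to obtain a step function $\ell$. Choose $t\in[0,1/8)$ and $i,j\in\{0,\dots,7\}$ uniformly and independently. Then
$$\omega\bigl(\ell(t+i/8),\ell(t+j/8)\bigr)$$
has a finitely supported distribution on the vertices and ends of $\wt\Gamma$. Order these points lexicographically by their reduced paths from $p(y)$, and take the quantiles of the distribution at levels $1/500,2/500,\dots,1$. Let $\Pi_0(y)$ be the set of these quantiles, over all lists of $y$.

Let $D(z)$ be the set of terminals reachable from $z$ by at most $d$ steps to a frequent neighbour. The \emph{probes} of $z$ are the points of $\Pi_0(y)$ for $y\in D(z)$, and the points $\omega(y',y'')$ for $y',y''\in D(z)$ in the same orbit. Their number is bounded.
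\end{defn}

\begin{lem}\label{l:probe}
Suppose that $z$ lies over a component of $Y$ with nontrivial group. For every tight placement $q$, the vertex $q(z)$ lies on the geodesic from $p(z)$ to a probe of $z$.
\end{lem}

\begin{proof}
We may assume $q(z)\ne p(z)$. Let $e$ be the last edge of $[p(z),q(z)]$, and let $H$ be the half-tree beyond $e$ together with its ends. Suppose that $H$ contains no probe of $z$. In particular $p(y)\notin H$ for $y\in D(z)$.

Say that a terminal $y$ \emph{enters} if $p(y)\notin H$ and $q(y)\in H$. If $y$ and $hy$ both enter and $h\ne1$, then $e$ and $h^{-1}e$ are coherently oriented edges of $[p(y),q(y)]$. So $e$ lies on the axis of $h$, and
\begin{equation}\label{e:axis}
\omega(y,hy)\in H\quad\text{or}\quad\omega(hy,y)\in H.
\end{equation}

Let $X$ be the set of terminals reachable from $z$ by steps to frequent neighbours, using only terminals that enter. If $|X|>d$, then $X\cap D(z)$ has more than $d$ elements. Two of them lie in one orbit, and \eqref{e:axis} gives a probe in $H$. Hence $|X|\le d$, and $D(z)$ contains $X$ and all frequent neighbours of its members.

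Let $v$ be a vertex of $q(X)$ farthest from $e$, and put $Z=X\cap q^{-1}(v)$. Call a terminal \emph{good} if it is not in $X$ and $q$ places it in $H$. The component of $\wt Y$ containing $z$ is infinite, so $\delta Z\ne\emptyset$. Apply tightness of $q$ to the edge from $v$ towards the origin of $e$. It shows that at least half of the links of $\delta Z$ lead to good terminals.

So for some $y\in Z$ and some orbit $O$, there are links from $y$ to $O\setminus Z$, and at least half of them lead to good terminals. The set $O\cap Z$ has at most one element. If that element fills more than half of the first list for $(y,O)$, take the second list; otherwise take the first. Good terminals fill at least $1/4$ of the chosen list.

A good frequent neighbour of $y$ would lie in $D(z)$. It would therefore enter, and so belong to $X$, which is absurd. Hence each good terminal occupies an interval shorter than $1/8$. The row $(\ell(t+i/8))_{0\le i\le7}$ has on average at least two good entries, and its good entries are distinct. With probability at least $1/7$ it therefore contains two distinct good terminals. Either $p$ places one of them in $H$, or both enter and \eqref{e:axis} applies.

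Thus the distribution in Definition~\ref{d:probe} gives $H$ mass at least $1/(7\cdot64)>1/500$. Since $p(y)\notin H$, the set $H$ is an interval in the lexicographic order. It therefore meets $\Pi_0(y)$, a contradiction.
\end{proof}

We store a model as one string over a bounded alphabet. Each strand is written between the names of its terminals, and each circle between brackets. The string is \emph{packed} if $\Theta(\log n)$ symbols are stored in each machine word. Packing and unpacking take time $O(n)$. Besides the classical linear time algorithms for weighted selection, sorting of strings, pattern matching and least cyclic rotation, we need two results.

\begin{prop}\label{p:tools}
\begin{enumerate}
\item {\rm\cite{KK}} A packed string of length $O(n)$ over a bounded alphabet can be preprocessed in time $O(n/\log n)$, so that the length of the longest common prefix of any two suffixes can be found in time $O(1)$.
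\item {\rm\cite{Me,Ze}} For fixed $d$, a sum of $m$ functions on $\mathbb R^d$, each the maximum of at most four affine functions, can be minimized over a box in $O(m)$ arithmetic operations.
\end{enumerate}
\end{prop}

The problem in (2) is dual to the $d$-dimensional linear multiple choice knapsack problem of~\cite{Ze}. The recursion in Megiddo's search, which solves it, has depth bounded in terms of $d$. So integer data of $O(\log n)$ bits produce only rational numbers of $O(\log n)$ bits.

To \emph{tighten} a core subgraph means to give the induced network on each of its components a tight placement, and to reattach the outside edges. By Lemma~\ref{l:prune} this increases no weight.

\begin{prop}\label{p:tight}
For a packed model of size at most $n$, each of the following takes time $O(n/\log n)$: computing $\mu$ for all pairs of disjoint local cuts at a vertex, collapsing an edge, blowing up a local cut, and tightening a core subgraph.
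\end{prop}

\begin{proof}
\emph{Step 1: blocks.} Divide the string into blocks of $b=\Theta(\log n)$ symbols, with $b$ so small that there are $O(\sqrt n)$ possible blocks. Count the occurrences of each block. The first three operations only count or rewrite symbols and pairs of consecutive symbols, where circles are read cyclically. Process the interior of each distinct block once. Process individually the $O(n/b)$ junctions between blocks, and the closing pairs of the $O(n/b)$ circles not contained in one block. Then add up the counts or concatenate the results.

For tightening we may assume that the subgraph $\Delta$ is connected. Only $O(n/b)$ strands of $N_\Delta$ are not determined within a single block. We list these individually, and list the others once for each distinct block, with multiplicities. The list has $O(n/b)$ entries and total length $O(n)$. Sort it, reading $b$ symbols as one digit, and merge entries with the same terminals and the same path, up to reversal. This takes time $O(n/b)$ and leaves $m=O(n/b)$ distinct strands.

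\emph{Step 2: paths.} Apply Proposition~\ref{p:tools}(1) to the concatenation of these strands and their inverses. Every path below is a bounded concatenation of subwords of words $\beta^\infty$, where each $\beta$ is a bounded concatenation of subwords of this text.

The common prefix of two such paths is found in time $O(1)$. Indeed, it suffices to compare $\beta^\infty$ with $\gamma^\infty$, where $|\beta|\le|\gamma|$. Compare $\beta$ with $\gamma\gamma$. If it is a prefix, compare $\gamma\gamma$ with its own shift by $|\beta|$. Either this finds the first mismatch, or $\beta^\infty=\gamma^\infty$ by the Fine--Wilf periodicity lemma. Consequently comparison, free reduction of products and cyclic reduction all take time $O(1)$.

\emph{Step 3: probes.} Using a spanning tree, test each graph component of the induced network for having trivial group. In such a component, move all terminals along the spanning tree to one of them; all its strands become trivial. For the other components compute the probes. Each list in Definition~\ref{d:probe} has $O(m)$ distinct rows, which a sweep over $t$ finds together with their probabilities. Weighted selection gives the quantiles in time $O(m)$.

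Choose orbit representatives $z_i$ of the terminals of these components. Some tight placement is reached by at most $n$ shortening slides. By Lemma~\ref{l:probe} it puts each $z_i$ on a segment $\rho_i$, obtained by truncating the geodesic from $p(z_i)$ to a probe at length $6n$. We try all choices of these segments.

\emph{Step 4: optimization along segments.} If $x\in[u_1,u_2]$ and $x'\in[u'_1,u'_2]$ in a tree, then
$$\dist(x,x')=\max_{i,j}\bigl(\dist(u_i,u'_j)-\dist(u_i,x)-\dist(u'_j,x')\bigr).$$
Each term is a lower bound, and equality holds when the geodesic $[u_i,u'_j]$ passes through $x$ and then $x'$. So Proposition~\ref{p:tools}(2) minimizes the total length over all real positions on the segments $\rho_i$ in time $O(m)$.

To obtain vertex positions, identify each edge of $\Delta$ with $[0,1]$. For $\theta\in(0,1)$, move each point to the endpoint of its edge on the same side of $\theta$. This is equivariant, and for uniform $\theta$ it preserves all distances in expectation. Hence one of the at most $2^d$ ways of rounding the coordinates is optimal too. We try them all.

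\emph{Step 5: rewriting.} Take the best placement found. Each new strand, of length $l$, can be written in packed form in time $O(1+l/b)$; a short period is repeated across a machine word by one multiplication. Rewrite each occurring block once and concatenate as in Step~1. The total length has not increased, so this takes time $O(n/b)$.
\end{proof}

We also need to choose among placements in an invariant way. For an edge $S$ of $\Gamma$, let $T_S$ be the tree obtained from $\wt\Gamma$ by collapsing all edges except the lifts of $S$. Placements in $T_S$ are defined as before.

\begin{defn}[Extreme placements]
Let $\mathcal O$ be the set of placements in $T_S$ that minimize the total length of the strands, measured in $T_S$. Call $q\in\mathcal O$ \emph{extreme} if there is an ordering $z_1,z_2,\dots$ of orbit representatives of the terminals such that each $q(z_i)$ has valence at most one in the subtree spanned by
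$$\{q'(z_i): q'\in\mathcal O,\ q'(z_j)=q(z_j)\text{ for all }j<i\}.$$
\end{defn}

This notion depends only on $N$ and the $F$-tree $T_S$.

\begin{prop}\label{p:extreme}
Suppose that every graph component of $N$ has non-abelian group. Then extreme placements exist. From a model of size at most $n$ one can compute, in time $O(n)$, a bounded list of tight placements in $\wt\Gamma$ whose projections include all extreme placements.
\end{prop}

\begin{proof}
Tight placements project into $\mathcal O$ by Lemma~\ref{l:prune}. Conversely, a shortest lift of $q\in\mathcal O$ is tight. Indeed, a shortening slide across $S$ would contradict $q\in\mathcal O$, and any other would give a shorter lift.

Let $p$ be the given placement, $p'$ a tight one, and $z$ a terminal. A spanning tree gives two loops at $z$ that represent non-commuting elements and use each strand at most twice. These elements move both $p(z)$ and $p'(z)$ by at most $2n$, so both points are within $n$ of both axes. In a free action, the overlap of the axes of non-commuting elements is at most the sum of their translation lengths. Hence $\dist(p(z),p'(z))\le6n$. So $\mathcal O$ is finite and extreme placements exist. Moreover, every tight placement lies on one of the choices of segments in Step~3 above.

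Go through all orderings, and suppose that $q(z_j)$ has been chosen for $j<i$. For each choice of segments, restrict $\rho_j$ to its part over $q(z_j)$ for $j<i$. Step~4 tests in time $O(n/\log n)$ whether given subsegments support a tight placement. By binary search, find the first and last vertices of $\rho_i$ that $z_i$ occupies in such a placement. The projections of these boundedly many vertices include every admissible value of $q(z_i)$. Continue with each of them.
\end{proof}

\section{Minimization}\label{s:min}

A \emph{fork} is a partition $\Omega=B_e\sqcup Z\sqcup Z'$ in which $Z$ and $Z'$ are essential local cuts at the origin of $e$. The following is a quantitative form of Whitehead's cut vertex lemma.

\begin{lem}\label{l:fork}
In a tight model, either some local cut is minimal, or there is a fork with $2\mu(Z,Z')\le\lambda$.
\end{lem}

\begin{proof}
Let $U$ be a minimal cut. Call a branch \emph{mixed} if it has ends in both $U$ and $U^c$. By compactness, only finitely many branches pointing away from a given vertex are mixed. By Lemma~\ref{l:prune}(1), an unmixed branch can be moved entirely to the side containing its ends, and $U$ stays minimal.

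Let $K$ be the union of the edges both of whose branches are mixed. It is empty or a finite subtree. Suppose it is empty. Start at any vertex and keep moving into a mixed branch. This walk cannot backtrack, so it stops at a vertex with no mixed branch. There $U$ can be made local.

Otherwise take two leaves of $K$. At each, let $e$ be the edge pointing into $K$. The other branches there are unmixed, so we can arrange that $B_e$, $U\setminus B_e$ and $U^c\setminus B_e$ form a fork. The sets $B_e^c$ for the two leaves are disjoint. Hence the two sets $L(U\setminus B_e,U^c\setminus B_e)$ are disjoint subsets of $\delta U$, and one has at most $\lambda/2$ elements.
\end{proof}

\begin{prop}\label{p:edge}
From a model of size at most $n$ one can compute, in time $O(n)$, a model of size $O(n)$ with an edge of weight $\lambda$.
\end{prop}

\begin{proof}
Repeat the following round.
\begin{enumerate}
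\item[(a)] Go through the edges in order of non-increasing weight. Collapse an edge if it is not a loop and has an endpoint lying on none of the earlier surviving edges. Let $e_1,\dots,e_r$ be the survivors, in order. Each $\Gamma_i=e_1\cup\dots\cup e_i$ is a core graph.
\item[(b)] Tighten $\Gamma_r,\Gamma_{r-1},\dots,\Gamma_1$, in this order.
\item[(c)] Let $\theta$ be the least of the numbers $c(Z)$, over essential local cuts, and $2\mu(Z,Z')$, over forks. If an essential local cut has capacity $\theta$, blow it up and stop. Otherwise take a fork with $2\mu(Z,Z')=\theta$ and $c(Z)\le c(Z')$, and blow up $Z$.
\end{enumerate}

Tightening $\Gamma_i$ only slides half-edges of later edges within components of $\Gamma_i$. So every $\Gamma_j$ remains a core graph of the same homotopy type. After (b) the following holds.
\begin{quote}
$(*)$ Let $e$ be an oriented lift of $e_i$. If a local cut $Z$ at its origin consists of terminals and of branches of edges $e_j$ with $j>i$, then $c(B_e\cup Z)\ge c(B_e)$.
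\end{quote}
Indeed, let $\Delta$ be the component of $\Gamma_i$ containing $e_i$. Just after $\Gamma_i$ is tightened, adding finitely many terminals of $N_\Delta$ to $B_e$ cannot lower its capacity, by Lemma~\ref{l:prune}(2). The later tightenings take place in $\Gamma_{i-1}$. They change neither $B_e$ nor the terminals of $N_\Delta$, regarded as subsets of $\Omega$. This proves $(*)$.

In particular the model is tight after (b), and $\theta\le\lambda$ by Lemma~\ref{l:fork}. So if the procedure stops, the last new edge has weight $\lambda$.

Suppose that a round does not stop. Then $c(Z)>\theta$, and \eqref{e:add} gives $c(Z)+c(Z')=c(B_e)+\theta$. Therefore
\begin{equation}\label{e:half}
c(B_e\cup Z)=c(Z')<c(B_e),\qquad c(Z)-\lambda\le\tfrac12\bigl(c(B_e)-\lambda\bigr).
\end{equation}
It follows that no weight ever exceeds $n$.

For a finite graph $G$, let $\xi(G)$ be the sum of $2b_1(C)-1$ over its components $C$ that are not trees. Deleting an edge never increases $\xi$, and deleting an edge of a core graph strictly decreases it. Thus $r\le2k-1$, and all the models have size $O(n)$. For the analysis only, put
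$$\Phi=\sum_{0\le j\le\log_2n}\xi\bigl(\Gamma(\lambda+2^j)\bigr).$$
Then $0\le\Phi\le(2k-1)(1+\log_2n)$.

No step increases any $\xi(\Gamma(s))$. A collapse in (a) is a homotopy equivalence on $\Gamma(s)$ if the edge lies in it, and otherwise leaves it unchanged. Before (b), $\Gamma(s)$ is empty or is one of the $\Gamma_i$. Afterwards it is a subgraph of the same $\Gamma_i$, and $\xi$ has dropped if it is a proper subgraph. After (c), the union of $\Gamma(s)$ with the new edge has the same $\xi$ as the old $\Gamma(s)$.

Consider again a round that does not stop, and let $e$ be a lift of $e_i$. By \eqref{e:half} we can choose $j\ge0$ with $2^j\le c(B_e)-\lambda<2^{j+1}$. For $s=\lambda+2^j$ we then have
$$c(Z)<s\le c(B_e).$$
If $\Gamma(s)$ lost an edge in (b), then $\Phi$ has dropped. Otherwise $\Gamma(s)$ is a core graph containing $\Gamma_i$. By $(*)$ and \eqref{e:half}, the cut $Z$ contains a branch of an edge of $\Gamma_i$, while $Z^c$ contains $B_e$. So after the blow-up, $\Gamma(s)$ together with the new edge is a core graph. The new edge has weight less than $s$, so $\xi(\Gamma(s))$ has dropped.

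Thus there are $O(\log n)$ rounds. Each takes time $O(n/\log n)$ by Proposition~\ref{p:tight}.
\end{proof}

\begin{defn}[Reduced models]
A model is \emph{reduced} if every vertex carries a loop, and for every $s$ the following holds: $\Gamma(s)$ is a core graph, and no cut of capacity less than $s$ separates two ends of a component of its preimage in $\wt\Gamma$.
\end{defn}

The least weight in a reduced model is $\lambda$.

\begin{prop}\label{p:reduced}
From a model of size at most $n$ one can compute a reduced model of size $O(n)$ in time $O(n)$. Collapsing a spanning tree of maximal weight in a reduced model gives a model that is shortest among all models on roses.
\end{prop}

\begin{proof}
For $k=1$, collapse $\Gamma$ to a loop and tighten. For $k\ge2$, find an edge $S$ of weight $\lambda$. Each component $\Delta$ of the complement of its interior has rank between $1$ and $k-1$. Collapse a spanning tree in $\Delta$, replace the model of $N_\Delta$ by a reduced one using induction, and reattach $S$.

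For $s\le\lambda$ the required condition is clear. Let $s>\lambda$, and let $U$ separate two ends of a lifted component of $\Gamma(s)$. This component lies in some $\wt\Delta$. All branches attached to $\wt\Delta$ are minimal. Move each one that $U$ divides to a side containing one of its ends. By Lemma~\ref{l:uncross}(1), this gives a cut of $N_\Delta$ of capacity at most $c(U)$, which separates the same two ends. Hence $c(U)\ge s$.

Now take any model on a rose. A loop in $\Gamma(s)$, cyclically reduced in that rose, uses no petal of weight less than $s$. Otherwise a branch of that petal would separate the two ends of a lift of the loop. Passing to homology, we see that at least $b_1(\Gamma(s))$ petals have weight at least $s$. So the length is at least $\sum_{s\ge1}b_1(\Gamma(s))$. A spanning tree of maximal weight contains a spanning forest of each $\Gamma(s)$, so collapsing it attains this bound.
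\end{proof}

\section{Choosing a splitting}\label{s:split}

\begin{conv}\label{c:split}
In this section $k\ge2$, $\lambda>0$, and every graph component of $N$ has non-abelian group.
\end{conv}

We consider models with a distinguished proper core subgraph $\Delta$, possibly empty or disconnected, such that:
\begin{itemize}
\item the edges outside $\Delta$, called \emph{light}, have weight $\lambda$;
\item the vertices outside $\Delta$ have valence at least three;
\item no minimal cut separates two ends of a component of the preimage of $\Delta$.
\end{itemize}
A reduced model with $\Delta=\Gamma(\lambda+1)$ has these properties. By Euler characteristic, any such model has at most $3k-3$ light edges.

Let $T$ be the tree obtained from $\wt\Gamma$ by collapsing each component of the preimage of $\Delta$. Let $A_v$ be the stabilizer of a vertex $v$ of $T$. Then $\Omega$ is the disjoint union of $\partial A_v$, the branches at $v$ and the terminals at $v$. The group $A_v$ permutes these branches and terminals freely.

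\begin{defn}[Saturated models]
A \emph{bunch} at $v$ is a minimal cut that is a finite union of branches and terminals at $v$, and that contains at least two and omits at least two of the branches at $v$. The model is \emph{saturated} if every bunch contains two branches in the same $A_v$-orbit.
\end{defn}

Suppose that a bunch $X$ shares a branch with $gX$, where $1\ne g\in A_v$. Then $X$ crosses $gX$. Indeed, both miss $\partial A_v$, and their sets of branches have the same finite size but are different, since $g$ has infinite order.

\begin{lem}\label{l:sat}
A saturated model of size $O(n)$ can be computed in time $O(n)$ from a model of size at most $n$.
\end{lem}

\begin{proof}
Start with a reduced model. Bunches at vertices with $A_v=1$ are found by inspection and blown up.

Suppose that $A_v\ne1$ and that $X$ is a bunch whose branches lie in distinct orbits. Choose $X$ minimal under inclusion among bunches with these branches. For $1\ne g\in A_v$, Lemma~\ref{l:uncross}(2) shows that $X\setminus gX$ is a bunch with the same branches. Hence $X\cap gX=\emptyset$. So in the induced network at $v$, the set $X$ consists of terminals in distinct orbits.

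Let $X=Z\sqcup Z'$, where $Z\ne\emptyset$ and $Z'$ contains a branch. Then $c(Z')\ge\lambda=c(X)$, so \eqref{e:add} gives $\mu(Z,Z')\ge c(Z)/2$. Also $c(Z)>0$ by Convention~\ref{c:split}. Thus for some $y\in Z$ and some orbit $O$, at least half of the links from $y$ to $O\setminus Z$, and at least one, lead to $Z'$. The set $O\cap X$ is then a single point of $Z'$, and it is a frequent neighbour of $y$. It follows that $X$ is connected under the symmetrized relation of being a frequent neighbour. Up to translation there are boundedly many such sets, and we test them all.

Given such a bunch $X$, fix a branch $z$ in it. Every subset of $X$ containing $z$ has capacity at least $\lambda$. By Menger's theorem there are $\lambda$ link-disjoint paths that start at $z$, run in $X$, and finish with the $\lambda$ links of $\delta X$. Move all of $X$ to the position of $z$, equivariantly. The inner endpoint of each link of $\delta X$ moves by at most the length of the preceding part of its path. All links inside $X$ become trivial. So the total length does not increase. Now $X$ is a local cut, and we blow it up.

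Each blow-up preserves the three properties above and adds a light edge. So there are at most $3k-3$ of them.
\end{proof}

For the rest of this section the model is saturated.

\begin{lem}\label{l:uncrossed}
If a minimal cut $U$ crosses no minimal cut, then it has the same ends as a branch of $T$.
\end{lem}

\begin{proof}
No edge of $T$ has two mixed branches. As in Lemma~\ref{l:fork}, there is a vertex $v$ with no mixed branch. Replacing $U$ by its complement, we may assume that it misses $\partial A_v$. By Lemma~\ref{l:uncross}(1) we may move each branch at $v$ to the side containing its ends. Then $U$ is a finite union of branches and terminals at $v$. It is not a bunch, since in a saturated model a bunch crosses a translate of itself. So $U$ or $U^c$ has the ends of a single branch.
\end{proof}

It remains to treat the case where every minimal cut crosses another. We add sets of links, and sets of terminals, modulo two. For a finite set $L$ of links, let $[L]$ be its class modulo the sets $\delta C$, where $C$ is a finite set of terminals. The lines in $L$ are determined by $[L]$.

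A \emph{triangle} is a partition $(P,Q,R)$ of $\Omega$ into three minimal cuts. By \eqref{e:add}, any two of them are joined by exactly $\lambda/2$ links.

\begin{lem}\label{l:halves}
For a triangle $(P,Q,R)$, the unordered pair $[L(P,Q)]$, $[L(P,R)]$ depends only on the set of ends of $P$.
\end{lem}

\begin{proof}
Let $(P',Q',R')$ be a triangle in which $P'$ has the same ends as $P$. Put $P''=P\cup P'$. By Lemma~\ref{l:uncross}(2), $(P'',Q\setminus P'',R\setminus P'')$ is a triangle. The inclusion $L(Q\setminus P'',R\setminus P'')\subseteq L(Q,R)$ is an equality, as both sets have $\lambda/2$ elements. Since $L(P,Q)=\delta Q+L(Q,R)$ and $Q\cap P''$ is finite, the class of $L(P,Q)$ is unchanged on passing to the new triangle. The same holds for $L(P,R)$, and for the second triangle. So we may assume $P=P'$.

Exchanging $Q'$ and $R'$ if necessary, we may assume that $Q\cap Q'$ and $R\cap R'$ both contain ends. Then $(P,Q\cap Q',R\cup R')$ is a triangle. Comparing cardinalities gives $L(P,Q)=L(P,Q\cap Q')=L(P,Q')$.
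\end{proof}

We call these two classes the \emph{halves} of any cut with the same ends as $P$. If $P$ crosses a minimal cut $U$, then
$$(P,\ U\setminus P,\ U^c\setminus P)\qquad\text{and}\qquad(P^c,\ U\cap P,\ U^c\cap P)$$
are triangles. No link joins opposite corners, so $P$ and $P^c$ have the same halves.

\begin{defn}[Quadratic models]
An \emph{axis} of $N$ is a geodesic of $\wt\Gamma$ joining the endpoints of a line. Its \emph{multiplicity} is the number of lines with these endpoints. The model is \emph{quadratic} if the following hold.
\begin{enumerate}
\item Each edge of $T$ is traversed by no lifted strand and by exactly two axes, each of multiplicity $\lambda/2$.
\item If $A_v=1$, then $v$ has valence three and any two branches at $v$ are joined by an axis.
\item If $A_v\ne1$ and $B$ is a branch at $v$, then the two axes leaving $B$ continue into $g_BB$ and $g_B^{-1}B$, for some $1\ne g_B\in A_v$.
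\end{enumerate}
\end{defn}

This can be tested in time $O(n)$, after sorting the circles by their roots up to rotation and inversion.

\begin{lem}\label{l:quad}
If every minimal cut crosses some minimal cut, then the model is quadratic.
\end{lem}

\begin{proof}
Let $B$ be a branch at $v$. It belongs to a triangle $(B,Q,R)$. Suppose that another branch $B'$ at $v$ meets both $Q$ and $R$. Since $v$ has at least three branches, we can name $Q$ and $R$ so that $Q\cap B'$ and $R\setminus B'$ contain ends. Then $(B,Q\cup B',R\setminus B')$ is a triangle by Lemma~\ref{l:uncross}(2). After finitely many such changes no branch at $v$ is divided. We may assume $\partial A_v\subseteq R$.

If $A_v=1$, there are no bunches at $v$, so $Q$ and $R$ contain one branch each. Thus $v$ has valence three, and $B$ shares one of its halves with each of the other two branches.

If $A_v\ne1$, then $B\cup Q$ is a bunch. Choose a bunch $X\supseteq B$ whose set $\bar X$ of branches is as small as possible. By saturation, $X$ crosses $gX$ and $g^{-1}X$ for some $1\ne g\in A_v$. For $h=g^{\pm1}$, the corners $X\cap hX$ and $X\setminus hX$ are minimal. By the choice of $X$, the one containing $B$ contains no other branch.

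If $\bar X\setminus h\bar X=\{B\}$ for both values of $h$, then $\bar X\cap g\bar X=\bar X\cap g^{-1}\bar X$. This would be a nonempty finite $g$-invariant set, which is impossible. So we may assume $\bar X\cap g^{-1}\bar X=\{B\}$. Then $\bar X\cap g\bar X=\{gB\}$, whence $\bar X\setminus g\bar X=\{B\}$ and $\bar X=\{B,gB\}$.

The corners $P=X\cap g^{-1}X$, $P^+=X\setminus P$ and $P^-=g^{-1}X\setminus P$ have the ends of $B$, $gB$ and $g^{-1}B$ respectively. No link joins $P$ to the fourth corner. The triangles $(P,P^+,X^c)$ and $(P,P^-,g^{-1}X^c)$ now show that the halves of $B$ are $[L(P,P^\pm)]$, and that they are shared with $g^{\pm1}B$.

In both cases, each half of $B$ is a half of another branch at $v$. The two branches of an edge have the same halves. So any half $[L]$ of $B$ belongs to all edges of an infinite ray in $T$. There are finitely many orbits of edges, each edge having at most two halves. Hence some $g\ne1$ fixes $[L]$. The lines in $L$ form a finite $g$-invariant set, so they all join $g^{-\infty}$ to $g^{+\infty}$.

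Let $L_0$ be the set of the other links in $L$. We claim that $[L_0]=0$. Write $L_0+gL_0=\delta C$ with $C$ finite. The sum $W=\sum_{j\in\mathbb Z}g^jC$ is locally finite, and no link has exactly one endpoint in $W$. So $W$ is the set of terminals of a union of components of $\wt Y$. It lies in finitely many $\langle g\rangle$-orbits, whereas every graph component has non-abelian stabilizer. Hence $W=\emptyset$. Therefore
$$W^+=\sum_{j\ge0}g^jC=\sum_{j<0}g^jC$$
is finite, and $\delta W^+=L_0$. This proves the claim.

Apply this to $L(B,Q)$ and $L(B,R)$. The links of $\delta B$ that are not lines form a set $\delta C'$ with $C'$ finite. This set is empty, since otherwise the symmetric difference of $B$ and $C'$ would have capacity less than $\lambda$. So each of $L(B,Q)$ and $L(B,R)$ consists of $\lambda/2$ lines with common endpoints, and it contains all lines with those endpoints. This proves (1). The sharing of halves found above gives (2) and (3).
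\end{proof}

A quadratic model defines a compact surface $\Sigma$, possibly disconnected or non-orientable. Take a rectangle for each light edge, a hexagon for each vertex outside $\Delta$, and an annulus for each light half-edge incident to $\Delta$. Glue the short sides of the rectangles to alternate sides of the hexagons and to intervals in the outer boundaries of the annuli. Do this so that the long sides of each rectangle follow its two axes. Attach the inner boundary of each annulus to $\Delta$ along the loop given by $g_B$.

The space $\Sigma\cup\Delta$ is homotopy equivalent to $\Gamma$. Call the unattached boundary circles of $\Sigma$ \emph{free}. Their lifts correspond bijectively to the axes that traverse edges of $T$. So $N$ is represented by a map $Y\to\Delta\cup\partial\Sigma$. The attached circles are nontrivial in $F$, so the components of $\Sigma$ are $\pi_1$-injective. Each lifted component has two boundary lines with different pairs of endpoints. Hence $\Sigma$ admits a hyperbolic metric with geodesic boundary.

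By an \emph{arc} we mean an essential arc in $\Sigma$ with endpoints on the free boundary. An embedded lift of an arc separates the universal cover of $\Sigma\cup\Delta$, and so defines a cut.

\begin{lem}\label{l:arc}
In a quadratic model, a minimal cut $U$ that crosses none of its translates has the same ends as the cut defined by a lift of a simple arc.
\end{lem}

\begin{proof}
A component of $\wt Y$ that traverses no edge of $T$ accumulates only on one set $\partial A_v$, which $U$ does not divide. If it is a line, it is not in $\delta U$. If it is a graph, all but finitely many of its terminals lie on one side of $U$, and by minimality all of them do. Thus $\delta U$ consists of the lines of exactly two axes.

One of them is a boundary line of a lifted component $\wt\Sigma$. The limit set of $\wt\Sigma$ is a Cantor set in a circle, and its gaps correspond to the boundary lines. The clopen set $U$ separates the endpoints of an even number of gaps. It never separates the endpoints of an attached boundary line. So the second axis also bounds $\wt\Sigma$.

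Let $\wt\alpha$ be the common perpendicular of these two lines, and $V$ the cut it defines. Then $\delta V=\delta U$. The symmetric difference of $U$ and $V$ has capacity zero, so it is inessential. Thus $U$ has the ends of $V$ or of $V^c$. If two distinct translates of $\wt\alpha$ met, their four boundary lines would be distinct and would alternate around the circle. The corresponding translates of $U$ would then cross. So $\wt\alpha$ projects to a simple arc.
\end{proof}

\begin{prop}\label{p:split}
From a model of size at most $n$ of a network $N$ as in Convention~\ref{c:split}, one can compute in time $O(n)$ a bounded list of models of size $O(n)$, each with a chosen edge, with the following property. If $N$ and $N'$ are equivalent along $\iota$, then some equivalence along $\iota$ carries $T_S$ to $T_{S'}$, for an edge $S$ on the list of $N$ and an edge $S'$ on the list of $N'$.
\end{prop}

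\begin{proof}
Compute a saturated model and list it with each of its light edges. If it is quadratic, we add further entries.

By the classification of surfaces, there are finitely many isotopy classes of simple arcs up to homeomorphisms of $\Sigma$ that fix $\partial\Sigma$ pointwise. Here isotopies may slide the endpoints along the boundary. Choose representatives, and extend each to a maximal system of disjoint non-isotopic simple arcs. Such a system again cuts $\Sigma$ into hexagons and annuli as above. Its dual graph, attached to $\Delta$, gives a model of $N$.

This model has the same size as the old one. Indeed, the number of arcs is fixed by the Euler characteristic, each dual edge has weight $\lambda$, and each loop $g_B$ is still traversed $\lambda/2$ times. We list these models with all their light edges. There are boundedly many gluing patterns for $\Sigma$, so the new patterns can be read from a fixed table, and the circles can be rewritten in time $O(n)$.

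Since $k\ge2$, all vertices of a tree $T_S$ have infinite valence. Distinct branches therefore have distinct sets of ends, and $T_S$ is recovered from these sets ordered by inclusion. So it suffices to match the ends of one branch of $S$ with those of one branch of $S'$.

Fix an equivalence along $\iota$. If some minimal cut of $N$ crosses no minimal cut, the same is true of its image. Then Lemma~\ref{l:uncrossed} gives $S$ and $S'$.

Otherwise the model of $N$ is quadratic, by Lemma~\ref{l:quad}. Take any light edge $S'$ for $N'$ and pull back one of its branches. By Lemma~\ref{l:arc}, the resulting partition of the ends comes from a simple arc $\alpha$. A homeomorphism fixing $\partial\Sigma$ takes one of our representatives to $\alpha$, up to isotopy. Extended by the identity on $\Delta$, it fixes the map $Y\to\Delta\cup\partial\Sigma$. It therefore gives a self-equivalence of $N$ along the identity of $Y$. Compose the given equivalence with it.
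\end{proof}

\section{Proof of the main result}

A \emph{labelling} of $N$ assigns reduced words in $a_1,\dots,a_k$ to its oriented strands, and cyclic words to its oriented circles, so as to define a network equivalent to $N$ along the identity of $Y$. Thus a model on a rose gives a labelling once the petals are oriented and named.

\begin{thm}\label{t:lists}
For all $k$ and $d$ there is an algorithm which, given a model of size at most $n$ of a network $N$, computes in time $O(n)$ a bounded list of labellings of $N$, each of size $O(n)$, with the following property. If $N$ and $N'$ are equivalent along $\iota$, then $\iota$ carries some labelling on the list of $N$ to some labelling on the list of $N'$.
\end{thm}

The two lists are computed independently, without knowledge of $\iota$. This matters for the induction, since after cutting two cyclic words into pieces we do not know which pieces correspond.

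\begin{proof}
We use induction on $k$, for all $d$ at once.

\emph{Step 1: abelian components.} Use spanning trees and Step~2 of Proposition~\ref{p:tight} to decide which graph components have trivial or cyclic group. Remove those with trivial group; their strands will be labelled $1$.

Let $K$ be a graph component with infinite cyclic group. Choose a generator $w$ of the maximal cyclic subgroup containing it. Up to homotopy, the map of $K$ factors through the loop $w$. The factorization is given by an integer cocycle $(n_e)$ on the strands, unique up to coboundary. Extracting the root of one nontrivial fundamental loop gives $w$ and such a cocycle in time $O(n)$.

Order the terminals of $K$. Consider the integer functions $t$ on them that vanish at the first terminal and minimize
$$m=\sum_e|n_e+t(e^+)-t(e^-)|,$$
where $e$ runs from $e^-$ to $e^+$. Take the lexicographically least such $t$, and replace $(n_e)$ by the corresponding cocycle. The result does not depend on the initial cocycle, because lexicographic order is invariant under translation.

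The values of $t$ are $O(n)$, and there are $O(n/\log n)$ distinct summands. So $t$ is found in time $O(n)$ by binary search, using Step~4 of Proposition~\ref{p:tight} on a line. Projecting a lift of $K$ to the axis of $w$, dividing by the translation length and rounding as in that step, we see that the cyclic length of $w^m$ is at most the total length of the strands of $K$.

Replace $K$ by an oriented circle reading $w^m$. In any labelling of the new network this circle reads $u^m$, where $u$ is not a proper power. Choose for $u$ its lexicographically least rotation, and label each strand $e$ of $K$ by $u^{n_e}$. This gives a labelling of the old network of the same length.

Do this for all orderings of the terminals and both choices of $w$, in every such component. An equivalence along $\iota$ matches these choices and the resulting cocycles, and induces an equivalence of the new networks. Matching labellings of the new networks give matching labellings of the old ones. So we may assume that every graph component has non-abelian group.

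If $k=1$, only circles remain, and we output the labellings given by the two generators of $F$. Now let $k\ge2$. Compute a reduced model, and hence $\lambda$.

\emph{Step 2: the case $\lambda=0$.} The components $\Delta_i$ of $\Gamma(1)$ have rank less than $k$, and every component of $Y$ maps into one of them. Compute the lists of the networks $N_{\Delta_i}$. For each ordering of the $\Delta_i$ and each choice of labellings from these lists, write the labellings in consecutive disjoint sets of the letters $a_1,\dots,a_k$. Since $F$ is the free product of suitable conjugates of the groups $\pi_1\Delta_i$ and a free group, this is a labelling of $N$.

Let $\phi$ be part of an equivalence from $N$ to $N'$, and let $A$ stabilize a lifted component of $\Gamma(1)$. No cut of capacity zero divides $\partial A$, and so none divides $\partial\phi(A)$. Hence $\phi(A)$ preserves a lifted component of $\Gamma'(1)$. The same holds for $\phi^{-1}$, and the stabilizers of distinct lifted components intersect trivially. So $\phi$ matches the stabilizers bijectively.

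Each component of $\wt Y$ has nontrivial stabilizer, which determines the lifted component in which it lies. Thus the equivalence restricts to equivalences of the induced networks. By induction, some outputs match.

\emph{Step 3: the case $\lambda>0$.} Go through the pairs $(\Gamma,S)$ of Proposition~\ref{p:split}, the placements of Proposition~\ref{p:extreme}, and both orientations of $S$. Removing the interior of $S$ leaves one or two components, of ranks between $1$ and $k-1$. Their induced networks have size $O(n)$ and at most $d+2$ terminals. Collapse spanning trees in these components and compute the lists of the induced networks.

For each choice of labellings from these lists, reassemble the strands and circles of $N$ as follows. If $S$ is non-separating, write $a_k^{\pm1}$ for each passage through $S$. If it is separating, use the first letters for the component containing the origin of $S$ and the remaining letters for the other component, and collapse $S$. In both cases we obtain a labelling of $N$ of size $O(n)$.

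Suppose that $N$ and $N'$ are equivalent along $\iota$. By Proposition~\ref{p:split}, some equivalence along $\iota$ carries a listed tree $T_S$ to a listed tree $T_{S'}$. Orient $S$ and $S'$ compatibly. Choose an extreme placement in $T_S$. Its image is extreme in $T_{S'}$, so lifts of both were considered.

The induced network at a vertex $v$ of $T_S$ is determined by the placement in $T_S$. Its lifted terminals are the terminals and half-edges at $v$, and its links correspond to the links of $N$ whose geodesics in $T_S$ contain $v$. So we obtain equivalences of the induced networks. They respect the half-edges of $S$, and the order in which the pieces occur along each strand and each circle. By induction they match some listed labellings. The reassembled labellings then correspond under $\iota$.

The recursion has depth at most $k$ and bounded branching. Each call takes time $O(n)$ outside its recursive calls, and increases sizes by a bounded factor. The total time is $O(n)$.
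\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Regard the inputs as networks with at most one terminal, as in Section~\ref{s:net}. For tuples of conjugacy classes, first compare and remove the trivial entries. Proposition~\ref{p:reduced} finds a shortest labelling, which is a minimal tuple in the orbit.

To decide equivalence, compute the two lists of Theorem~\ref{t:lists}. The tuples are equivalent if and only if the lists have a common member. This requires boundedly many entrywise comparisons of tuples of words or of cyclic words. Each takes linear time by pattern matching.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{B}]
For (1), compare a tuple of $r\le k$ elements with $(a_1,\dots,a_r)$. For (2), recall that an outer automorphism of the fundamental group is induced by a homeomorphism exactly when it permutes the conjugacy classes of the boundary curves up to inversion~\cite[Theorem~8.8]{FM}. Append the boundary classes to the first tuple. Append them to the second in every order and with every choice of orientations, and apply Theorem~\ref{A}.
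\end{proof}

\begin{thebibliography}{99}

\bibitem{Ca} C.~H.~Cashen, \emph{Splitting line patterns in free groups}, Algebr. Geom. Topol. \textbf{16} (2016), 621--673.

\bibitem{CM} C.~H.~Cashen and N.~Macura, \emph{Line patterns in free groups}, Geom. Topol. \textbf{15} (2011), 1419--1475.

\bibitem{CV} M.~Culler and K.~Vogtmann, \emph{Moduli of graphs and automorphisms of free groups}, Invent. Math. \textbf{84} (1986), 91--119.

\bibitem{DKL} E.~A.~Dinits, A.~V.~Karzanov and M.~V.~Lomonosov, \emph{On the structure of a family of minimal weighted cuts in a graph}, in: Studies in Discrete Optimization, Nauka, Moscow, 1976, 290--306.

\bibitem{EP} A.~Evangelidou and P.~Papasoglu, \emph{A cactus theorem for end cuts}, arXiv:1110.5084.

\bibitem{FM} B.~Farb and D.~Margalit, \emph{A Primer on Mapping Class Groups}, Princeton University Press, 2012.

\bibitem{Ka} I.~Kapovich, \emph{Clusters, currents, and Whitehead's algorithm}, Experiment. Math. \textbf{16} (2007), 67--76.

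\bibitem{Ka2} I.~Kapovich, \emph{Generic-case complexity of Whitehead's algorithm, revisited}, arXiv:1903.07040.

\bibitem{KSS} I.~Kapovich, P.~Schupp and V.~Shpilrain, \emph{Generic properties of Whitehead's algorithm and isomorphism rigidity of random one-relator groups}, Pacific J. Math. \textbf{223} (2006), 113--140.

\bibitem{KK} D.~Kempa and T.~Kociumaka, \emph{String synchronizing sets: sublinear-time BWT construction and optimal LCE data structure}, Proc. STOC 2019; arXiv:1904.04228.

\bibitem{Khan} B.~Khan, \emph{The structure of automorphic conjugacy in the free group of rank two}, Contemp. Math. \textbf{349} (2004), 115--196.

\bibitem{Lee} D.~Lee, \emph{A tighter bound for the number of words of minimum length in an automorphic orbit}, J. Algebra \textbf{305} (2006), 1093--1101.

\bibitem{LLL} A.~K.~Lenstra, H.~W.~Lenstra and L.~Lov\'asz, \emph{Factoring polynomials with rational coefficients}, Math. Ann. \textbf{261} (1982), 515--534.

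\bibitem{Me} N.~Megiddo, \emph{Linear programming in linear time when the dimension is fixed}, J. ACM \textbf{31} (1984), 114--127.

\bibitem{MS} A.~G.~Myasnikov and V.~Shpilrain, \emph{Automorphic orbits in free groups}, J. Algebra \textbf{269} (2003), 18--27.

\bibitem{RVW} A.~Roig, E.~Ventura and P.~Weil, \emph{On the complexity of the Whitehead minimization problem}, Internat. J. Algebra Comput. \textbf{17} (2007), 1611--1634.

\bibitem{Sh} V.~Shpilrain, \emph{Automorphic orbits in free groups: recent progress}, J. Groups Complex. Cryptol. \textbf{18} (2026), no.~1; arXiv:2510.00889.

\bibitem{Wh} J.~H.~C.~Whitehead, \emph{On equivalent sets of elements in a free group}, Ann. of Math. \textbf{37} (1936), 782--800.

\bibitem{Ze} E.~Zemel, \emph{An $O(n)$ algorithm for the linear multiple choice knapsack problem and related problems}, Inform. Process. Lett. \textbf{18} (1984), 123--128.

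\end{thebibliography}

\end{document}
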